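\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cJ}{\mathcal J}\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Poisson Statistics for Optimal Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

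\begin{abstract}
Sarnak's optimal lifting problem is guided by a random model, in which the matrices of $\SL_n(\Z)$ of norm at most $T$ reduce to independent uniform elements of $\SL_n(\Z/N\Z)$. The density theorems confirm the exponent predicted by this model. We confirm the model itself for pairs, with the exact constant, for every $n\ge2$ and all $T\ge N^{1+\epsilon}$. Here the norm is averaged over Euclidean structures on $\Z^n$. The range is essentially optimal, and the Ramanujan bounds reach only $T>N^{1+1/n}$. We deduce that at the critical radius the number of lifts has Poisson variance, and that its law tends to the Poisson law as $n\to\infty$. We also find the order of magnitude of the counting function of $\Gamma(N)$ at all scales, which disproves a conjecture of Golubev and Kamber for every $n\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, $G=\SL_n(\R)$ and $\Gamma_1=\SL_n(\Z)$. Let $\Gamma(N)$ be the principal congruence subgroup of level $N$, and put
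\[
d=n(n-1),\qquad V=[\Gamma_1:\Gamma(N)]\asymp N^{n^2-1}.
\]
There are $\asymp T^d$ elements of $\Gamma_1$ of norm at most $T$ (\cite{DRS}). Their reductions can therefore cover most of $\SL_n(\Z/N\Z)$ only if $T\gg N^{1+1/n}$. The \emph{Optimal Lifting Property} says that $T=N^{1+1/n+\epsilon}$ is enough. Sarnak proved it for $n=2$ (\cite{Sarnak}). Golubev and Kamber (\cite{GK}) made it the main application of the density conjecture of Sarnak and Xue (\cite{SX}), and it is now known for all $n$ and $N$ (\cite{AB,JK,ABN}).

Behind this property is the expectation that the reductions fall independently and uniformly. That model predicts much more than an exponent. It gives the number of coincidences at every scale, a Poisson law for the number of lifts at the critical scale, and a limit law for the smallest lift. These predictions are the subject of this article.

To state the results, give $\Omega=\Gamma_1\backslash G$ its invariant probability measure. A point $x\in\Omega$ is the lattice $x^{-1}\Z^n$. For $x,y\in G$ we measure $\gamma\in\Gamma_1$ by the size of $x^{-1}\gamma y$, so that $x$ and $y$ choose Euclidean structures on the target and the source of $\gamma$. Let $\Omega_T\subset\Omega$ consist of the lattices with no non-zero vector shorter than $T^{-n^2}$. Its complement has measure $O(T^{-n^3})$. The limiting distribution of $\Gamma_1/T$ is the measure
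\[
\mu=\frac{1}{\zeta(2)\cdots\zeta(n)}\,\frac{dA}{d(\det A)}
\]
on the real $n\times n$ matrices of rank $n-1$.

\begin{thm}\label{thm:pairs}
Fix $n\ge2$, $\epsilon>0$ and $\Phi\in C_c(M_n(\R)^2)$. As $T\to\infty$, uniformly in $1\le N\le T^{1-\epsilon}$,
\[
\iint_{\Omega_T^2}\ \sum_{\substack{\gamma\ne\gamma'\in\Gamma_1\\ \gamma\equiv\gamma'\bmod N}}\Phi\Big(\frac{x^{-1}\gamma y}{T},\frac{x^{-1}\gamma' y}{T}\Big)\,dx\,dy
=\frac{T^{2d}}{V}\Big(\int\Phi\,d(\mu\otimes\mu)+o(1)\Big).
\]
\end{thm}

Thus two distinct matrices are congruent with probability $(1+o(1))/V$. The exponent in the range cannot be improved, since distinct congruent matrices differ by at least $N$ in some entry.

For the second theorem, let $\|\cdot\|_2$ be the Frobenius norm. Given $\lambda>0$, define $T$ by
\begin{equation}\label{eq:crit}
\mu(\|A\|_2\le1)\,T^d=\lambda V.
\end{equation}
For $u\in\SL_n(\Z/N\Z)$ let
\[
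L_{x,y}(u)=\#\{\gamma\in\Gamma_1:\ \gamma\equiv u\bmod N,\ \|x^{-1}\gamma y\|_2\le T\}.
\]
When $u$ is uniform, the law of $L_{x,y}(u)$ depends only on the image of $(x,y)$ in $\Omega^2$.

\begin{thm}\label{thm:poisson}
Let $\lambda,\delta>0$, let $n\ge n_0(\lambda,\delta)$ and let $N\ge N_0(n,\lambda,\delta)$. For all $(x,y)\in\Omega^2$ outside a set of measure $\delta$, the law of $L_{x,y}(u)$ is within $\delta$, in total variation, of the Poisson law of mean $\lambda$.
\end{thm}

The lifts of the identity do not follow the random model. Let $\mathbf N(T,N)$ be the number of $\gamma\in\Gamma(N)$ whose entries are at most $T$ in absolute value. The next theorem involves no averaging.

\begin{thm}\label{thm:count}
Let $T,N\ge1$, $H=1+T/N$ and
\[
\mathbf M=H^{n(n-1)/2}\prod_{k=1}^{n-1}\Big(1+\frac{H^k}{N}\Big).
\]
Then $H^{-\epsilon}\,\mathbf M\ll_{n,\epsilon}\mathbf N(T,N)\ll_n \mathbf M\,(\log 2H)^{C}$, where $C$ depends only on $n$.
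\end{thm}

\subsection{The Relation to Earlier Work}

Spectral bounds, including the Ramanujan conjecture, estimate the sum in Theorem~\ref{thm:pairs} with an error at least as large as the omitted diagonal, which has order $T^d$. They detect the main term only when $T^d$ is much larger than $V$. In the same way, the counting theorem of Assing and Blomer (\cite{AB}), completed by Jana and Kamber (\cite{JK}) and by Assing, Blomer and Nelson (\cite{ABN}), reads
\begin{equation}\label{eq:ABN}
\mathbf N(T,N)\ll_\epsilon (TN)^\epsilon\big(T^d/V+T^{d/2}\big).
\end{equation}
Theorem~\ref{thm:count} implies \eqref{eq:ABN}, and saves a power of $N$ for $N\le T\le N^{2+2/n-\epsilon}$. For the equivalence of such counting bounds with spectral density in the cocompact case, see \cite{GK,Lutsko}.

Nestoridi and Sarnak (\cite{NS}) conjectured that the number of non-backtracking paths between two vertices of a Ramanujan graph has Poisson variance. They attribute the case of several arithmetic families of graphs to Sarnak and Zubrilina (see \cite{SZ}). This is the closest precedent for Theorem~\ref{thm:pairs} known to us, and it concerns rank one. Theorem~\ref{thm:poisson} resembles the Poisson law for short vectors of a random lattice in high dimension, which goes back to Rogers (see \cite{Sod,Klartag}). In that setting Rogers' formula supplies the higher moments, whereas we have only two.

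The results have two limitations. We do not prove the Poisson law for a fixed $n$, and we do not prove Theorems~\ref{thm:pairs} and~\ref{thm:poisson} at the single point $x=y=I$.

\subsection*{Structure of the Article}

Section~\ref{sec:app} contains consequences and open problems, and Section~\ref{sec:ideas} outlines the method. Sections~\ref{sec:prelim} and~\ref{sec:char} count matrices with a given characteristic polynomial. Section~\ref{sec:avg} averages the resulting arithmetic factor. The three theorems are proved in Sections~\ref{sec:pairs}, \ref{sec:poisson} and~\ref{sec:count}.

\section{Applications and Open Problems}\label{sec:app}

\subsection{The Variance}

For every fixed $x$, the mean of $L_{x,y}(u)$ over $y$ and $u$ is $\lambda+o(1)$, uniformly in $x$, and likewise with $x,y$ exchanged (see \eqref{eq:first}). Theorem~\ref{thm:pairs} extends to indicator functions of products of balls by approximation from above and below. This gives:

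\begin{cor}
Fix $n\ge2$ and $\lambda>0$. As $N\to\infty$,
\[
\iint_{\Omega_T^2}\frac1V\sum_u\big(L_{x,y}(u)-\lambda\big)^2\,dx\,dy\longrightarrow\lambda .
\]
In particular, by Cauchy--Schwarz, $L_{x,y}(u)=0$ with probability at most $1/(1+\lambda)+o(1)$.
\end{cor}

\subsection{The Smallest Lift}

Let $r$ be the least value of $\|x^{-1}\gamma y\|_2$ over the lifts $\gamma$ of $u$. When $x,y,u$ are random, $\log r$ measures the distance between two independent points of $\Gamma(N)\backslash G$. Applying Theorem~\ref{thm:poisson} to the event $L_{x,y}(u)=0$ gives:

\begin{cor}
If first $N\to\infty$ and then $n\to\infty$, the random variable $\mu(\|A\|_2\le1)\,r^d/V$ converges in law to an exponential variable of mean $1$.
\end{cor}

\subsection{The Conjecture of Golubev and Kamber}

It is conjectured in \cite[Subsection 2.6]{GK} that $\mathbf N(T,N)$ has order $T^d/V+(T/N)^{d/2}+1$, up to $T^\epsilon$. This keeps only the first and the last terms in the expansion of $\mathbf M$. At $T=N^{1+2/n}$ the conjectured order is $N^{n-1}$, while $\mathbf M\gg N^{n-1}\cdot N^{1-2/n}$. Hence the conjecture is false for every $n\ge3$. For example, when $n=3$ and $T=N^{5/3}$ the true order is $N^{7/3}$, and the conjectured one is $N^2$.

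\subsection{Open Problems}

The main question left open is the following.

\begin{conj}
For every fixed $n\ge2$, $\lambda>0$ and $x,y\in G$, the law of $L_{x,y}(u)$ tends to the Poisson law of mean $\lambda$ as $N\to\infty$.
\end{conj}

It would also be interesting to extend Theorem~\ref{thm:pairs} to other arithmetic groups.

\section{Main Ideas of the Proofs}\label{sec:ideas}

A congruent pair has the form $\gamma'=\gamma(I+NX)$ with $X$ integral. We sort the pairs by the characteristic polynomial $\chi_X$. The equation $\det(I+NX)=1$ says that $\chi_X(s)-s^n$ vanishes at $s=-1/N$. By Gauss's lemma this means that
\begin{equation}\label{eq:fg}
\chi_X(s)=f_q(s):=s^n+(1+Ns)\,q(s),\qquad q=\sum_{j=0}^{n-2}q_js^j\in\Z[s].
\end{equation}
So the congruence becomes a linear condition on the polynomial.

To count the matrices with a given polynomial we add a cyclic vector and unfold. This is a geometric form of the method of Jacquet and Zagier (\cite{JZ}). For irreducible $f$ it gives an archimedean density times an Euler product $w(f)$, as in \cite{FLN,Yun}. For the other polynomials an induction gives an upper bound that loses only logarithms. A special case of that bound is the estimate for integer matrices with a given characteristic polynomial that was conjectured in \cite{OS}.

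We then average $w(f_q)$ over $q$. As in \cite{DKS}, we replace $w$ by a short Euler product outside a small set. The input for this is a theorem of Thorner and Zaman.

Finally, the process of lifts is invariant under $G$. When $n$ is large, a small random diagonal matrix changes the norms of typical matrices almost independently. Theorem~\ref{thm:pairs} shows that pairs of lifts are typical. Independent displacements produce a Poisson law, by a principle that goes back to Dobrushin (\cite{Dob}).

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the operator norm. Outside Section~\ref{sec:poisson}, implied constants may depend on $n$, and $C$ is a constant depending on $n$ that may change from line to line.

\subsection{Lattices}

We use $dg=dA/d(\det A)$ on $G$ and $dh=|\det h|^{-n}\prod dh_{ij}$ on $\GL_n$. The space $\cL_n=G/\Gamma_1$ of unimodular lattices then has mass $\zeta_*=\zeta(2)\cdots\zeta(n)$. The space $\widetilde\cL_n=\GL_n(\R)/\GL_n(\Z)$ of all lattices has the measure $d\Lambda\,dD/D$, where $D$ is the covolume. For $\psi\in C_c(M_n(\R))$, integrating first over the last row shows that
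\begin{equation}\label{eq:first}
T^{-d}\int_\Omega\sum_{\gamma\in\Gamma_1}\psi(x^{-1}\gamma y/T)\,dy=\frac{T^{-d}}{\zeta_*}\int_G\psi(g/T)\,dg\longrightarrow\int\psi\,d\mu .
\end{equation}

Let $\cL_n(K)\subset\cL_n$ consist of the lattices with no non-zero vector shorter than $1/K$. By Minkowski's theorems, such a lattice has a basis of vectors of length $O(K^{n-1})$, and its sublattices of rank $m$ have covolume $\gg K^{-m}$.

We use two more standard facts. First, up to isometry, a lattice $\Lambda\in\cL_n$ with a primitive sublattice $\Lambda_1$ of rank $m$ and covolume $D$ has the form
\[
\Lambda=\{(a+yb,b):a\in\Lambda_1,\ b\in\Lambda_2\},\qquad \Lambda_1\in D^{1/m}\cL_m,\quad \Lambda_2\in D^{-1/(n-m)}\cL_{n-m},
\]
where $y$ lies in the torus $\Hom(\R^{n-m},\R^m)/\Hom(\Lambda_2,\Lambda_1)$. For isometry invariant functions, summing over $\Lambda_1$ and integrating over $\Lambda$ is the same as integrating against a constant times
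\begin{equation}\label{eq:unfold}
D^n\,\frac{dD}{D}\,d\Lambda_1\,d\Lambda_2\,dy,
\end{equation}
with $dy$ the probability measure. Second, if $E$ is a rational subspace for a Euclidean lattice $\cH$, then
\begin{equation}\label{eq:dual}
\covol(E\cap\cH)=\covol(\cH)\covol(E^\perp\cap\cH^*).
\end{equation}

\subsection{Fiber Integrals}

Let $C_f$ be the companion matrix of a monic polynomial $f$ of degree $n$. Over any local field, the map $(h,f)\mapsto(X,v)=(hC_fh^{-1},he_1)$ is a bijection onto the pairs in which $v$ is cyclic for $X$. Its inverse has $h=(v,Xv,\dots,X^{n-1}v)$. Moreover,
\begin{equation}\label{eq:krylov}
dX\,dv=|\det h|\,dh\,df.
\end{equation}
Indeed, both sides transform in the same way under $\GL_n$, and at $h=I$ the Jacobian matrix is triangular with diagonal entries $\pm1$.

For a function $F$ on $M_n(\R)$ put
\[
J(F,f)=\int_{\GL_n(\R)}F(hC_fh^{-1})\,\beta(he_1)\,|\det h|\,dh,
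\]
where $\beta\ge0$ has integral $1$ on $\R^n$. Integrating first over the centralizer $\R[C_f]^\times$ shows that $J$ does not depend on $\beta$. It also shows that for squarefree $f$, $J(F,f)$ is $|\disc f|^{1/2}$ times the orbital integral of $F$, up to a constant depending only on the number of real roots. By \eqref{eq:krylov}, it is then the fiber integral of $F\,dX$ for the map $X\mapsto\chi_X$. For $a\in\R$ and $t>0$ we have
\begin{equation}\label{eq:scale}
J\big(F(aI+t\,\cdot),\chi_X\big)=t^{-d/2}J(F,\chi_{aI+tX}).
\end{equation}
By Fatou's lemma, $J(F,f)$ is lower semicontinuous in $f$ when $F\ge0$ is continuous.

We regard polynomials of degree at most $n$ as binary forms of degree $n$, with some norm $|\cdot|$. The map $(A,B)\mapsto\det(sA-B)$ is a submersion over the forms $Q$ with non-zero discriminant. For such $Q$ and $\Phi\in C_c(M_n(\R)^2)$, let $\cJ(\Phi,Q)$ be the fiber integral of $\Phi\,dA\,dB$. It is continuous in $Q$. The substitution $A=g/T$, $B=AX$ gives, for monic squarefree $f$,
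\begin{equation}\label{eq:pencil}
J(F_{\Phi,T},f)=T^d\cJ(\Phi,T^{-n}f),\qquad\text{where } F_{\Phi,T}(X)=\int_G\Phi(g/T,gX/T)\,dg.
\end{equation}

\begin{lem}\label{lem:arch}
If $\disc Q\ne0$, then $\cJ(\Phi,Q)\ll_\Phi\log^C(2+1/|Q|)$. Moreover, let $T\ge1$, $H>0$ and $F^{T,H}(X)=\vol\{g\in G:\|g\|\le T,\ \|gX\|\le H\}$. Then for every real monic $f$ of degree $n$,
\[
J(F^{T,H},f)\ll(TH)^{d/2}\log^C(2T).
\]
\end{lem}

\begin{proof}
Let $\Xi$ be Harish-Chandra's function on $G$. We use two published bounds. Matrix coefficients of $\mathrm{SO}(n)$-fixed unit vectors in $L^2(G)$ are at most $\Xi$ (\cite{CHH}). For large $C$, the orbital integrals of $\Xi(g)(1+\log\|g\|)^{-C}$ at regular semisimple $\gamma\in G$, multiplied by $|\disc\chi_\gamma|^{1/2}$, are bounded (\cite[Theorem 5]{HC}).

We may assume that $|Q|\ll_\Phi1$, since otherwise $\cJ=0$. After rotating the two variables of $Q$, and multiplying $A,B$ by a reflection if needed, we have $Q=T^{-n}f$. Here $f$ is monic with bounded coefficients and $T^{-n}\asymp|Q|$. Choose a constant $a>1$ larger than twice the absolute value of each root of $f$. For $\chi_X=f$ put $\gamma=(X+aI)/\det(X+aI)^{1/n}\in G$. Then
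\[
F_{\Phi,T}(X)\ll_\Phi\vol\{g:\|g\|\ll_\Phi T,\ \|g\gamma\|\ll_\Phi T\}\ll_\Phi T^d\,\Xi(\gamma),
\]
and the left side vanishes unless $\|\gamma\|\ll_\Phi T^n$. Hence $J(F_{\Phi,T},f)\ll_\Phi T^d\log^C(2+T)$, and \eqref{eq:pencil} gives the first claim.

For the second claim, \eqref{eq:scale} reduces us to $H=T$. Bound $F^{T,T}$ by $F_{\Phi,T}$ for a fixed $\Phi\ge0$, and note that $|T^{-n}f|\gg T^{-n}$. This settles squarefree $f$, and lower semicontinuity settles the rest.
\end{proof}

\subsection{Ideals}

For monic $f\in\Z[s]$ of degree $n$, let $a_f(k)$ be the number of ideals of index $k$ in $R_f=\Z[s]/(f)$. This is multiplicative in $k$ and depends only on $f$ modulo $k$. Pairing $a,b\in R_f$ by the coefficient of $s^{n-1}$ in $ab$ gives a unimodular form. By duality, $a_f(k)$ is also the number of $R_f$-modules in $R_f\otimes\Q$ that contain $R_f$ with index $k$. Put
\[
Z_p(f)=\sum_{k\ge0}a_f(p^k)p^{-k}.
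\]
This makes sense for $f\in\Z_p[s]$ as well.

\begin{lem}\label{lem:ideals}
Uniformly in $f$, $p$ and $k\ge1$, we have $a_f(p^k)\ll k^np^{k-\lceil k/n^3\rceil}$. Consequently $Z_p(f)=1+O(1/p)$, and $\sum_{k\le Y}a_f(k)/k\ll\log^C(2Y)$.
\end{lem}

\begin{proof}
We use Szekeres's normal form (\cite{Sz}). Let $I\subset\Z_p[s]$ be an ideal of index $p^k$ that contains $f$. Let $p^{k_i}\Z_p$ be the set of coefficients of $s^i$ in the elements of $I$ of degree at most $i$. Then $k_0\ge\dots\ge k_n=0$ and $\sum k_i=k$. Put $r_i=k_{i-1}-k_i$.

Choose $g_i\in I$ of degree $i$ with leading coefficient $p^{k_i}$. These generate $I$, and
\[
p^{r_i}g_i=sg_{i-1}+\sum_{j<i}b_{ij}g_j .
\]
By adjusting $g_1,g_2,\dots$ in turn we may assume that $0\le b_{ij}<p^{r_i}$. The monic polynomials $u_i=p^{-k_i}g_i$ satisfy
\[
u_i=su_{i-1}+\sum_{j<i}b_{ij}\,p^{k_j-k_{i-1}}u_j,
\]
so they are integral. For given $(k_i)$ there are $\prod p^{ir_i}=p^k$ tuples $(b_{ij})$, and the tuple determines $I$.

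Choose $i$ with $r=r_i\ge k/n^2$. The recursion shows that $u_l\in(u_i,p^r)$ for $l\ge i$, and $p^r$ divides $g_l$ for $l<i$. Hence $u_i$ divides $f$ modulo $p^r$. Fix all parameters except $b=b_{i,i-1}$, so that $u_i=(s+b)u_{i-1}+t$ with $\deg t<i-1$. Expand $f/u_i$ in powers of $1/s$. The coefficient of $1/s$ is an integral polynomial in $b$ with leading term $(-b)^{n-i+1}$, and it must vanish modulo $p^r$. So $b$ is within $p^{-r/n}$ of one of at most $n$ roots in $\overline\Q_p$. This holds for a proportion at most $np^{-\lceil r/n\rceil}$ of the values of $b$. Summing over the $O(k^n)$ choices of $(k_i)$ completes the proof.
\end{proof}

Suppose that $f$ is irreducible, with field $\mathbb K=\Q[s]/(f)$. The series $\sum a_f(k)k^{-z}$ has the same Euler factors as $\zeta_{\mathbb K}(z)$ at all $p\nmid\disc f$. The remaining factors converge for $\operatorname{Re}z>1-n^{-3}$. Therefore $\sum_{k\le Y}a_f(k)\sim w(f)Y$, where
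\begin{equation}\label{eq:w}
w(f)=\operatorname*{Res}_{z=1}\zeta_{\mathbb K}(z)\prod_{p\mid\disc f}\frac{Z_p(f)}{\zeta_{\mathbb K,p}(1)}=\prod_p\Big(1-\frac1p\Big)Z_p(f).
\end{equation}
The last product is taken in increasing order of $p$. The classical upper bound for the residue and the Brauer--Siegel theorem give
\begin{equation}\label{eq:wbounds}
|\disc f|^{-\epsilon}\ll_\epsilon w(f)\ll\log^C(2|\disc f|).
\end{equation}
For reducible $f$ we put $w(f)=0$.

\section{Matrices with a Given Characteristic Polynomial}\label{sec:char}

Let $f\in\Z[s]$ be monic of degree $n$. Consider triples $(\Lambda,X,v)$, where $X\in\End\Lambda$, $\chi_X=f$, and $v\in\Lambda$ is cyclic for $X$ over $\R$. Such a triple is the same as a pair $(h,M)$, where $h=(v,\dots,X^{n-1}v)$ and $M=h^{-1}\Lambda$ is an $R_f$-module containing $R_f$. If the index is $k$, then $\covol\Lambda=|\det h|/k$. So for every measurable $\Psi\ge0$,
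\begin{equation}\label{eq:master}
\int_{\widetilde\cL_n}\sum_{(X,v)}\Psi(X,v,\covol\Lambda)=\sum_{k\ge1}a_f(k)\int_{\GL_n(\R)}\Psi\Big(hC_fh^{-1},he_1,\frac{|\det h|}{k}\Big)dh .
\end{equation}

\begin{prop}\label{prop:irr}
If $f$ is irreducible and $F\in C_c(M_n(\R))$, then
\[
\int_{\cL_n}\ \sum_{X\in\End\Lambda,\ \chi_X=f}F(X)\,d\Lambda=w(f)J(F,f).
\]
\end{prop}

\begin{proof}
Every non-zero $v\in\Lambda$ is cyclic, so
\begin{equation}\label{eq:short}
\covol\Lambda\le|v|^n\|X\|^{d/2}.
\end{equation}
Hence only a compact set of lattices contributes. Apply \eqref{eq:master} to $\Psi=F(X)\rho^{-n}\beta(v/\rho)\phi(D)$, with $\beta$ and $\phi$ continuous, non-negative and compactly supported on $\R^n$ and $(0,\infty)$, and with $\int\beta=1$. Let $\rho\to\infty$ and put $c=\int\phi(D)D^{-2}dD$. The left side tends to $c$ times the integral in the proposition. On the right, replace $h$ by $\rho h$. Then
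\[
\rho^{-n}\sum_ka_f(k)\,\phi(\rho^n|\det h|/k)\longrightarrow c\,w(f)\,|\det h|,
\]
and this expression is $O_{f,\phi}(|\det h|)$. Dominated convergence finishes the proof.
\end{proof}

We next count pairs $(A,X)$, where $A\colon\Lambda\to\Lambda'$ is a group isomorphism between two unimodular lattices and $X\in\End\Lambda$. Summing over $A$ of positive determinant and integrating over $\Lambda'$ is the same as integrating over $A\in G$. Negative determinants contribute a factor $2$.

\begin{lem}\label{lem:cyclic}
Let $n\ge1$, $K\ge2$ and $0<T,H,\rho\le K$. Consider the triples $(A,X,v)$ with $\chi_X=f$, with $v\in\Lambda$ cyclic, and with $\|A\|\le T$, $\|AX\|\le H$, $|Av|\le\rho$. Their number, integrated over $(\Lambda,\Lambda')\in\cL_n^2$, is $\ll\rho^n(TH)^{d/2}\log^CK$.
\end{lem}

\begin{proof}
There are no triples if $T<1$. Fix $A=g\in G$ with $\|g\|\le T$, and let $F_g(X)=\one_{\|gX\|\le H}$. Shrinking $\Lambda$ can only increase the count, so we may apply \eqref{eq:master} with $\covol\Lambda\in[1/2,1]$. Then $|\det h|\asymp k$. Also $k\ll K^C$, since $\|g^{-1}\|\le T^{n-1}$. The result is
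\[
\ll\sum_{k\ll K^C}\frac{a_f(k)}k\,\rho^nJ(F_g,f).
\]
Now integrate over $g$, and apply Lemmas~\ref{lem:arch} and~\ref{lem:ideals}.
\end{proof}

\begin{prop}\label{prop:general}
Let $\mathcal O$ be a $\GL_n(\Q)$-conjugacy class of matrices, of dimension $2e$. Let $K\ge2$ and $0<T,\nu,1/\nu\le K$. Let $P(\Lambda,\Lambda')$ be the number of pairs $(A,X)$ with $X$ in the class $\mathcal O$, $\|A\|\le T$ and $\|AX\|\le T/\nu$. Then, uniformly in $\mathcal O$,
\[
\iint_{\cL_n(K)^2}P(\Lambda,\Lambda')\,d\Lambda\,d\Lambda'\ll T^d\nu^{-e}\log^CK .
\]
\end{prop}

\begin{proof}
We use induction on $n$. Put $H=T/\nu$. Let $f_1$ be the minimal polynomial of the class and $m$ its degree. The vectors whose annihilator is not $(f_1)$ lie in at most $n$ proper subspaces. Let $\rho$ be a large constant times $K^{n-1}$. For each pair $(A,X)$ there are then $\gg\rho^n$ vectors $v\in\Lambda$ with annihilator $(f_1)$ and $|Av|\le\rho$. It is enough to count these triples $(A,X,v)$ and divide by $\rho^n$. If $m=n$, then $e=d/2$ and Lemma~\ref{lem:cyclic} gives the result. Assume from now on that $l=n-m>0$.

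\emph{The block form.} Put $W=\R[X]v$. The ring $\R[s]/(f_1)$ is self-injective, so $W$ has an $X$-invariant complement. The map induced on $\R^n/W$ therefore has the remaining invariant factors of $X$. If its class has dimension $2e_2$, then the formula for the dimension of a centralizer gives
\begin{equation}\label{eq:e}
e=e_2+m(m-1)/2+(m-1)l.
\end{equation}
Apply \eqref{eq:unfold} to $\Lambda_1=\Lambda\cap W$ and to $\Lambda_1'=A\Lambda_1$, with parameters $D,\Lambda_2,y$ and $D',\Lambda_2',y'$. The maps $A$ and $B=AX$ are block upper triangular. Their diagonal blocks are $A_i$ and $B_i=A_iX_i$, for $i=1,2$.

The lattice $\Lambda_1$ contains $v,\dots,X^{m-1}v$, so $D,D'$ lie in $[K^{-C},K^C]$. The lattices $\Lambda_2,\Lambda_2'$ are generated by vectors of length $O(K^{n-1})$, so after rescaling they lie in $\cL_l(K^C)$. We keep only these consequences of the condition $\Lambda,\Lambda'\in\cL_n(K)$.

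\emph{The corner blocks.} Fix $v$ and the diagonal blocks. Let $\cH=\Hom(\Lambda_2,\Lambda_1')$, which has covolume $D^mD'^{\,l}$, and put
\[
\alpha(y,y')=(A_1y-y'A_2,\ B_1y-y'B_2).
\]
Integrality says that $(A_{12},B_{12})+\alpha(y,y')\in\cH^2$. The invariant complement shows that $(A_{12},B_{12})$ lies in the image $E$ of $\alpha$, which is a rational subspace. The map $\alpha$ induces a surjection from the torus of $(y,y')$ onto $E/(E\cap\cH^2)$. So the number of corner blocks, averaged over $y,y'$, equals
\[
\frac{\vol\{(A_{12},B_{12})\in E:\ \|A_{12}\|\le T,\ \|B_{12}\|\le H\}}{\covol(E\cap\cH^2)}.
\]
The first projection maps $E\cap\cH^2$ onto $\cH$. Its kernel on $E$ is $E_0=\{A_1(X_1y-yX_2)\}$.

Under the trace pairing, $\cH^*=\Hom(\Lambda_1',\Lambda_2)$, and $E_0^\perp$ consists of the $\psi$ with $\psi A_1X_1=X_2\psi A_1$. Since $v$ generates $W$ and $f_1(X_2)=0$, the map $\psi\mapsto\psi(Av)$ is an isomorphism $E_0^\perp\to\R^l$. It has norm at most $\rho$ and sends $E_0^\perp\cap\cH^*$ into $\Lambda_2$. Thus $\dim E_0=(m-1)l$, and \eqref{eq:dual} gives $\covol(E_0\cap\cH)\ge\covol(\cH)\rho^{-l}D^{-1}$. The average number of corner blocks is therefore
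\begin{equation}\label{eq:corner}
\ll T^{ml}H^{(m-1)l}\rho^{\,l}D^{1-2m}D'^{\,-2l}.
\end{equation}

\emph{The diagonal blocks.} When the four smaller lattices are rescaled to covolume $1$, the bound $T$ becomes $T_1=T(D/D')^{1/m}$ for the first block and $T_2=T(D'/D)^{1/l}$ for the second. The bound $\rho$ becomes $\rho D'^{\,-1/m}$. By Lemma~\ref{lem:cyclic} and the induction hypothesis, the two blocks contribute at most $\log^CK$ times
\[
\rho^mD'^{\,-1}T_1^{m(m-1)}\nu^{-m(m-1)/2}\cdot T_2^{l(l-1)}\nu^{-e_2}.
\]
Multiply this by \eqref{eq:corner}, by $(DD')^n$ and by $\rho^{-n}$. By \eqref{eq:e}, the product is $T^d\nu^{-e}T_2^{-l}$. The second block exists only if $T_2\ge1$. Integrating against $dD\,dD'/(DD')$ costs $O(\log^2K)$.
\end{proof}

\section{Averaging the Arithmetic Factor}\label{sec:avg}

\begin{prop}\label{prop:avg}
Fix $\epsilon>0$ and let $N\le T$. Let $\mathcal B\subset\Z^{n-1}$ be a box of polynomials $q$ as in \eqref{eq:fg}, with all sides at least $T^\epsilon$, on which $|q_j|\le T^{n+1}$. Then, as $T\to\infty$, uniformly in $N$ and $\mathcal B$,
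\[
\frac1{|\mathcal B|}\sum_{q\in\mathcal B}w(f_q)=\frac{N^{n^2-1}}V+o(1).
\]
\end{prop}

We need the following weak form of the Chebotarev theorem for families that Thorner and Zaman derive from their zero density estimate.

\begin{thm}[\cite{TZ}]\label{thm:TZ}
Let $\mathfrak F$ be a set of Galois number fields with group $S_n$ and absolute discriminant at most $Y$. Suppose that each member meets at most $M$ members in a field other than $\Q$. Let $\eta>0$. For all but $O_\eta(MY^\eta)$ fields in $\mathfrak F$, for every conjugacy class $\mathcal C$ and every $t\ge\exp\sqrt{\log Y}$, the number of primes up to $t$ with Frobenius in $\mathcal C$ is
\[
\frac{|\mathcal C|}{n!}\pi(t)+O_\eta\Big(\frac{t}{\log^2t}\Big).
\]
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
If $\chi_X=f_q$, the characteristic polynomial of $I+NX$ is
\begin{equation}\label{eq:Q}
Q_q(s)=(s-1)^n+s\sum_{j=0}^{n-2}N^{n-j}q_j(s-1)^j .
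\end{equation}

\emph{Step 1: a sieve.} For $p\nmid N$, the map $q\mapsto Q_q$ is a bijection modulo $p$ onto the monic polynomials with constant term $(-1)^n$. For large $p$, each squarefree factorization type $(k_i)$ occurs for a proportion $\gg1$ of them. To see this, note that $\prod\F_{p^{k_i}}$ has $\asymp p^{n-1}$ elements of norm $1$, and only $O(p^{n-2})$ of them have a repeated eigenvalue.

Consider the primes $p\nmid N$ in $[T^{\epsilon/4},2T^{\epsilon/4}]$, with any $O(\log T)$ of them removed, and prescribe a type at each. For two such primes, the corresponding events in $\mathcal B$ are independent up to $O(T^{-\epsilon/2})$. By Chebyshev's inequality, the proportion of $q\in\mathcal B$ that miss all the prescribed types is $O(T^{-\epsilon/5})$.

A subgroup of $S_n$ that meets every conjugacy class is $S_n$. Hence the splitting field $\mathbb L_q$ of $f_q$ has group $S_n$, except for a proportion $O(T^{-\epsilon/5})$ of $\mathcal B$. If $\mathbb L_q$ has group $S_n$ and contains a given quadratic field, the sign of Frobenius is prescribed at all but $O(\log T)$ primes. So this also happens for a proportion $O(T^{-\epsilon/5})$, uniformly in the quadratic field.

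\emph{Step 2: shortening the product.} Two $S_n$-fields that meet non-trivially share their quadratic subfield. We may therefore apply Theorem~\ref{thm:TZ} to the $S_n$-fields $\mathbb L_q$, with $Y=T^C$ and $M\ll|\mathcal B|T^{-\epsilon/5}$. A root of $Q_q$ is a unit of $\mathbb L_q$ whose conjugates are at most $T^C$. Units of degree at most $n!$ that are not roots of unity have logarithmic embedding bounded away from $0$. So each field comes from $O(\log^CT)$ values of $q$. For small $\eta$, the exceptional $q$ form a proportion $O(T^{-\epsilon/6})$ of $\mathcal B$.

Put $z=\exp\sqrt{\log Y}$ and $w_z(q)=\prod_{p\le z}(1-1/p)Z_p(f_q)$. For $p\nmid\disc f_q$, the factor at $p$ in \eqref{eq:w} is $1+(r_p-1)/p+O(p^{-2})$, where $r_p$ is the number of fixed points of Frobenius. The mean number of fixed points on $S_n$ is $1$. For non-exceptional $q$, partial summation gives $\sum_{p>z}(r_p-1)/p\ll1/\log z$. The primes $p>z$ that divide the discriminant contribute $1+O((\log T)/z)$. Hence $w(f_q)=(1+o(1))w_z(q)$ for these $q$. Both sides are always $O(\log^CT)$, so it remains to average $w_z$.

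\emph{Step 3: passing to local averages.} Expand $\prod_{p\le z}Z_p(f_q)$ as the sum of $a_{f_q}(k)/k$ over the $k$ with no prime factor above $z$. Let $\sigma=1/\log z$. Lemma~\ref{lem:ideals} gives $\sum_{j\ge1}a_f(p^j)p^{-j(1-\sigma)}\ll1/p$ for $p\le z$ and $T$ large. So the terms with $k>T^{\epsilon/3}$ contribute
\[
\ll T^{-\epsilon\sigma/3}\log^Cz=o(1),
\]
uniformly in $q$. A term with $k\le T^{\epsilon/3}$ is periodic in $q$ modulo $k$. Its mean over $\mathcal B$ differs from its mean over a period by $O(kT^{-\epsilon}\log^CT)$. Therefore the mean of $w_z$ over $\mathcal B$ is
\begin{equation}\label{eq:local}
\prod_{p\le z}\Big(1-\frac1p\Big)\int_{\Z_p^{n-1}}Z_p(f_q)\,dq+o(1).
\end{equation}

\emph{Step 4: the local averages.} Put $c_p=\prod_{i=2}^n(1-p^{-i})$. Apply \eqref{eq:krylov} over $\Q_p$, and sort $h$ by the module $h^{-1}\Z_p^n$. For $X$ uniform in $M_n(\Z_p)$, this shows that $\chi_X$ has density
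\[
\vol(\GL_n(\Z_p))\,Z_p(f)=c_p(1-1/p)Z_p(f).
\]
This density is continuous by Lemma~\ref{lem:ideals}. The map $(t,q)\mapsto f_q-ts^{n-1}$ is a measure preserving bijection onto the monic polynomials. At $\chi_X$ the coordinate $t$ equals $(\det(I+NX)-1)/N$.

So $c_p$ times the factor at $p$ in \eqref{eq:local} is the density at $0$ of this function of $X$. If $p\mid N$, the function reduces to the trace modulo $p$, and the density is $1$. If $p\nmid N$, the density is $|\SL_n(\F_p)|/p^{n^2-1}=c_p$. Hence \eqref{eq:local} equals $\prod_{p\mid N}c_p^{-1}+o(1)$, which is $N^{n^2-1}/V+o(1)$.
\end{proof}

\section{The Pair Correlation}\label{sec:pairs}

In this section we prove Theorem~\ref{thm:pairs}. Implied constants may depend on $\Phi$. Put $\Lambda=y^{-1}\Z^n$, $\Lambda'=x^{-1}\Z^n$, $A=x^{-1}\gamma y$ and $A'=x^{-1}\gamma'y$. Then $A'=A(I+NX)$ with $0\ne X\in\End\Lambda$. We integrate over $\cL_n^2$, which multiplies the left side of the theorem by $\zeta_*^2$.

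\subsection{Irreducible Polynomials}

The norms of $A^{-1}A'\in\End\Lambda$ and $A'A^{-1}\in\End\Lambda'$ are $O(T^n)$. If $\chi_X$ is irreducible, then \eqref{eq:short} shows that both lattices lie in $\Omega_T$ once $T$ is large. So the truncation can be ignored. By Proposition~\ref{prop:irr}, \eqref{eq:scale} and \eqref{eq:pencil}, these pairs contribute
\begin{equation}\label{eq:irr}
N^{-d/2}\,T^d\sum_qw(f_q)\,\cJ(\Phi,T^{-n}Q_q).
\end{equation}
By \eqref{eq:Q}, $T^{-n}Q_q=T^{-n}(s-1)^n+Q^{t}$, where
\[
Q^t=s\sum_{j=0}^{n-2}t_j(s-1)^j,\qquad t_j=N^{n-j}q_j/T^n .
\]
The points $t=t(q)$ form a rectangular lattice in $\R^{n-1}$. Its mesh is at most $(N/T)^n\le T^{-2\epsilon}$, and its covolume is $\kappa=N^{(n-1)(n+2)/2}T^{-d}$.

Let $\Sigma_T=\kappa\sum_qw(f_q)\delta_{t(q)}$ and $\bar w=N^{n^2-1}/V\asymp1$. By Proposition~\ref{prop:avg}, every cube of side at least $T^{-\epsilon}$ in a fixed bounded set has $\Sigma_T$-mass $\bar w+o(1)$ times its volume. Away from the null set $\{\disc Q^t=0\}$, the integrand in \eqref{eq:irr} converges locally uniformly to $\cJ(\Phi,Q^t)$. It has bounded support, and by Lemma~\ref{lem:arch} it is
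\[
\ll\min\big(\log^C(2+1/|t|),\ \log^CT\big).
\]
Splitting $|t|$ dyadically, we see that a small neighborhood of the null set contributes little, uniformly in $T$. Hence
\[
\kappa\sum_qw(f_q)\,\cJ(\Phi,T^{-n}Q_q)=\bar w\int\cJ(\Phi,Q^t)\,dt+o(1).
\]
The extreme coefficients of $\det(sA-A')$ are $\det A$ and $\pm\det A'$, and $t$ is a unimodular linear coordinate on the others. By Fubini's theorem the last integral equals $\zeta_*^2\int\Phi\,d(\mu\otimes\mu)$. Since $d/2+(n-1)(n+2)/2=n^2-1$, the contribution \eqref{eq:irr} is $\zeta_*^2$ times the right side of the theorem.

\subsection{Reducible Polynomials}

Put $H=T/N\ge T^\epsilon$. Apply Proposition~\ref{prop:general} with $\nu=N$. A class of $X$ of dimension $2e$ contributes $\ll T^dN^{-e}\log^CT$. We claim that the sum over the non-zero classes that occur, with reducible characteristic polynomial, satisfies
\begin{equation}\label{eq:red}
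\sum N^{-e}\ll N^{-(n-1)}H^{n(n-2)}\log^CT .
\end{equation}
This will finish the proof, because $T^{2d}/V\asymp T^dN^{-(n-1)}H^{n(n-1)}$.

The polynomial $Q=\det(sA-A')$ has coefficients $O(T^n)$, and it determines the class up to $O(1)$ choices. Write $Q=\prod\pi_i^{r_i}$ with distinct monic irreducible $\pi_i$ of degree $k_i$, and fix the numbers $k_i,r_i$. The Mahler measures $M_i\ge1$ of the $\pi_i$ satisfy $\prod M_i^{r_i}\ll T^n$.

Each $\pi_i$ has constant term $\pm1$, and equals $N^{k_i}\phi((s-1)/N)$ for a monic $\phi\in\Z[s]$. As in \eqref{eq:Q}, two such polynomials with the same constant term differ by $s\sum_{j\le k_i-2}N^{k_i-j}q_j(s-1)^j$, with $q_j\in\Z$. So there are $\ll\prod_{j=2}^{k_i}(1+M/N^j)$ choices of $\pi_i$ with $M_i\le M$.

The function $\log M\mapsto\sum_j\log^+(M/N^j)$ is convex and vanishes at $0$. After a dyadic decomposition of the $M_i$, the number of $Q$ is therefore at most $\log^CT$ times
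\[
\prod_{j=2}^{k}\Big(1+\frac{T^{n/r}}{N^j}\Big)\ll H^{n(k-1)}N^{b},\qquad b=\sum_{j=2}^k\max\Big(\frac nr-j,0\Big),
\]
where $(k,r)$ is one of the pairs $(k_i,r_i)$. Since $Q$ is reducible, $k\le n-1$. It remains to check that $N^{b-e}\ll N^{-(n-1)}$.

If $k=1$, then $b=0$. A non-scalar class has $e\ge n-1$. A non-zero scalar $X$ has $I+NX=-I$, so $N\le2$.

If $k\ge2$, we use that the centralizer has dimension at most $kr^2+(n-kr)^2$. This gives $2e\ge kr(2n-kr-r)$. For $r=1$,
\[
e\ge kn-\frac{k(k+1)}2=b+n-1 .
\]
For $r\ge2$ we have $n\ge4$ and $r\le n/2$, so $e\ge kr(n-r)/2\ge k(n-2)$. Also $b\le(k-1)(n/2-2)$. Thus $e-b\ge(k-1)n/2+n-2\ge n-1$. This proves \eqref{eq:red} and Theorem~\ref{thm:pairs}.\qed

\section{The Poisson Law}\label{sec:poisson}

In this section we prove Theorem~\ref{thm:poisson}. Here $o(1)$ refers to the limit in which first $N\to\infty$ and then $n\to\infty$.

Let $x,y\in\Omega$ and $u_1,u_2\in\SL_n(\Z/N\Z)$ be independent and uniform. With $T$ as in \eqref{eq:crit}, put
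\[
\Pi_j=\{x^{-1}\gamma y/T:\ \gamma\equiv u_j\bmod N\},\qquad j=1,2.
\]
The joint law of $(\Pi_1,\Pi_2)$ is invariant under left multiplication by $G$. Let $\mu_\lambda$ be the multiple of $\mu$ that gives mass $\lambda$ to $\{\|A\|_2\le1\}$. Let $\mathcal E$ be the event that $x,y\in\Omega_T$.

As $N\to\infty$, the intensity of $\Pi_j$ tends to $\mu_\lambda$ by \eqref{eq:first}. This remains true on $\mathcal E$, since \eqref{eq:first} holds with either $x$ or $y$ fixed. On $\mathcal E$, the intensity of pairs of distinct points in $\Pi_i\times\Pi_j$ tends to $\mu_\lambda\otimes\mu_\lambda$. For $i=j$ this is Theorem~\ref{thm:pairs}, and for $i\ne j$ it is the same theorem at level $1$. We ignore the event $u_1=u_2$, which has probability $1/V$. These limits hold for all bounded, compactly supported test functions that are continuous almost everywhere.

\subsection{Typical Matrices}

For a matrix $A$ with rows $A_i$, put
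\[
\tau(A)=d\log\|A\|_2,\qquad b(A)=\Big(\frac{n|A_i|^2}{\|A\|_2^2}-1\Big)_{i=1}^n .
\]
Multiplying one row by $t>0$ scales $\mu$ by $t^{n-1}$. So the row lengths are distributed as a multiple of $\prod r_i^{n-2}dr_i$. It follows that under $\mu_\lambda$ the coordinate $\tau$ has density $\lambda e^\tau$. It is independent of $b$, and $b$ has the law obtained by replacing the $|A_i|^2$ with independent $\chi^2_{n-1}$ variables. For two independent samples $b,b'$ from this law, the law of large numbers gives
\begin{equation}\label{eq:typical}
|b|^2\to2,\qquad\max_i|b_i|\to0,\qquad\langle b,b'\rangle\to0
\end{equation}
in probability as $n\to\infty$.

Fix $\sigma,M>0$, and let $S_j=\{A\in\Pi_j:\tau(A)\le M\}$. Then $\E|S_j|=\lambda e^M+o(1)$. By the limits of the two intensities, with probability $1-o(1)$ every point and every pair of points in $S_1\cup S_2$ satisfies \eqref{eq:typical} up to $o(1)$. We call such a configuration typical.

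\subsection{A Random Displacement}

Let $z_1,\dots,z_n$ be independent random signs with average $\bar z$, independent of everything else. Put
\[
h=\diag\big(e^{\sigma(z_i-\bar z)/n}\big)\in G.
\]
With $a=\bar z+\langle z,b(A)\rangle/n\in[-1,1]$, we have
\[
\frac{\|hA\|_2^2}{\|A\|_2^2}=e^{-2\sigma\bar z/n}\Big(\cosh\frac{2\sigma}n+a\sinh\frac{2\sigma}n\Big).
\]
Taking logarithms gives
\[
\tau(hA)-\tau(A)=\Big(1-\frac1n\Big)\sigma\langle z,b(A)\rangle+\sigma^2(1-a^2)+O_\sigma(1/n).
\]
Condition on a typical configuration with a bounded number of points. Then $a\to0$ in probability. By \eqref{eq:typical} and Lindeberg's theorem, the displacements of the points converge jointly to independent copies of a normal variable $\xi$ with mean $\sigma^2$ and variance $2\sigma^2$. The convergence of the joint distribution functions is uniform.

Put $p(\tau)=\Prob(\tau+\xi\le0)$, and let $\xi'$ be an independent copy of $\xi$. Then
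\[
\int_\R\lambda e^\tau p\,d\tau=\lambda\,\E e^{-\xi}=\lambda,\qquad
\int_\R\lambda e^\tau p^2\,d\tau=\lambda\,\E\min(e^{-\xi},e^{-\xi'})\le\lambda(\E e^{-\xi/2})^2=\theta,
\]
where $\theta=\lambda e^{-\sigma^2/2}$. Let $\lambda_M=\int_{-\infty}^M\lambda e^\tau p\,d\tau$ and $P_j=\sum_{A\in S_j}p(\tau(A))$. The limits of the two intensities give
\[
\E\sum_{A\in S_j}p(\tau(A))^2\le\theta+o(1),\qquad\E\big[(P_j-\lambda_M)^2\one_{\mathcal E}\big]\le\theta+o(1).
\]

Let $Z_j$ be the number of $A\in\Pi_j$ with $\tau(hA)\le0$, and let $Z_j'$ count only those in $S_j$. Given the configuration, $(Z_1',Z_2')$ is asymptotically a pair of sums of independent Bernoulli variables with parameters $p(\tau(A))$. By Le Cam's inequality, each sum is within $\sum p(\tau(A))^2$ of a Poisson variable of mean $P_j$. That variable is within $|P_j-\lambda|$ of a Poisson variable of mean $\lambda$.

By invariance, $(Z_1,Z_2)$ has the law of $(L_{x,y}(u_1),L_{x,y}(u_2))$. In particular $\E Z_j=\lambda+o(1)$, while $\E Z_j'=\lambda_M+o(1)$. So $\Prob(Z_j\ne Z_j')\le\lambda-\lambda_M+o(1)$. Altogether, $(L_{x,y}(u_1),L_{x,y}(u_2))$ is within
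\[
2\theta+2\sqrt\theta+4(\lambda-\lambda_M)+o(1)
\]
of a pair of independent Poisson variables of mean $\lambda$. Choosing $\sigma$ large and then $M$ large shows that this distance is $o(1)$.

Finally, let $p_k(x,y)$ be the probability over $u$ that $L_{x,y}(u)=k$, and let $\pi_k=e^{-\lambda}\lambda^k/k!$. We have shown that $\E p_k\to\pi_k$ and $\E p_k^2\to\pi_k^2$. Hence $p_k\to\pi_k$ in $L^2(\Omega^2)$. The total variation distance $\sum_k\max(\pi_k-p_k,0)$ therefore tends to $0$ in mean. This proves Theorem~\ref{thm:poisson}.\qed

\section{Counting in the Principal Congruence Subgroup}\label{sec:count}

In this section we prove Theorem~\ref{thm:count}.

\subsection{The Upper Bound}

Write $\gamma=I+NX$, so that $\|X\|\ll H$ and $\chi_X=f_q$. The coefficient of $s^{n-k}$ in $f_q$ is $Nq_{n-1-k}+q_{n-k}$, where $q_{n-1}=q_{-1}=0$, and it is $O(H^k)$. By induction on $k$ we get $q_{n-1-k}\ll H^k/N$. So there are $\ll\prod_{k<n}(1+H^k/N)$ possible polynomials.

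For all $\Lambda,\Lambda'$ in a fixed small neighborhood of $\Z^n$, each $X$ gives a pair as in Proposition~\ref{prop:general}, with $T=2$ and $\nu\asymp1/H$. Since $e\le d/2$, each polynomial accounts for $\ll H^{d/2}\log^C(2H)$ matrices. This proves the upper bound.

\subsection{The Lower Bound}

The upper triangular unipotent matrices give $\mathbf N(T,N)\gg H^{d/2}$. Fix a small $\epsilon>0$ and a small constant $c>0$, and put $H_1=H^{1-(d+1)\epsilon}$. If $H$ is bounded or $cH_1^{n-1}<2N$, then $\mathbf M\ll H^{d/2+C\epsilon}$ and we are done.

Otherwise, consider the $q$ with even coefficients, with $q_0\equiv2\bmod4$, and with $|q_{n-1-k}|\le cH_1^k/N$ for $1\le k<n$. There are $\gg\prod_{k<n}(1+H_1^k/N)$ of them. Each $f=f_q$ is Eisenstein at $2$, hence irreducible. Let $R(\Lambda)$ be the number of $X\in\End\Lambda$ with $\chi_X=f$ and $\|X\|\le H_1$.

Fix a continuous $F$ with $0\le F\le\one_{\|X\|\le1}$ that equals $1$ near $0$. Then $J(F,s^n)>0$. If $c$ is small, \eqref{eq:scale} and lower semicontinuity give $J(F(\cdot/H_1),f)\gg H_1^{d/2}$. By Proposition~\ref{prop:irr} and \eqref{eq:wbounds},
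\[
\int_{\cL_n}R(\Lambda)\,d\Lambda\gg_\epsilon H^{-\epsilon}H_1^{d/2}.
\]
Every non-zero lattice vector is cyclic. So Lemma~\ref{lem:cyclic}, with $T=2$ and $\rho=2H^{-\epsilon}$, bounds the part of this integral outside $\cL_n(H^\epsilon)$ by $O(H^{-n\epsilon}H_1^{d/2}\log^CH)$. As $n\ge2$, some $\Lambda\in\cL_n(H^\epsilon)$ has $R(\Lambda)\gg_\epsilon H^{-\epsilon}H_1^{d/2}$.

Write $\Lambda=g\Z^n$ with $\|g\|\ll H^{(n-1)\epsilon}$. The integer matrices $g^{-1}Xg$ have norm $\ll H^{d\epsilon}H_1=H^{1-\epsilon}$. For large $H$, the matrices $I+Ng^{-1}Xg$ are therefore counted by $\mathbf N(T,N)$. Summing over $q$ gives $\mathbf N(T,N)\gg_\epsilon H^{-C\epsilon}\mathbf M$.\qed

\section*{Index}

\begin{itemize}
\item $d=n(n-1)$ is the growth exponent, and $V$ is the index of $\Gamma(N)$.
\item $\mu$ is the limiting measure on matrices of rank $n-1$.
\item $\cL_n$ is the space of unimodular lattices, and $\cL_n(K)$ is its truncation.
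\item $f_q$ and $Q_q$ are the characteristic polynomials of $X$ and $I+NX$.
\item $J$ and $\cJ$ are the fiber integrals for one matrix and for a pair.
\item $a_f$, $Z_p$ and $w$ are the ideal count, its local sum and its mean value.
\end{itemize}

\end{document}
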